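# Hölder continuity of the derivative of the time constant in generalized first-passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study first-passage percolation on $\mathbb Z^d$, $d\ge2$, in which an edge is closed with probability $1-p$ and otherwise carries a finite weight of law $F$. Cerf and Dembin (for the chemical distance) and Can, Nakajima and Nguyen (for general $F$) proved that the time constant is Lipschitz in $p$ away from $p_c$. We prove that it is differentiable at every $p\in(p_c,1)$, and that the derivative is locally Hölder continuous with an exponent depending only on $d$. The only assumption is $F(0)<p_c$. The proof shows that the sum of influences in Russo's formula, divided by the distance, converges at a polynomial rate.

## 1. Introduction

### 1.1. Model and main results

First-passage percolation (FPP) studies the random metric produced by i.i.d. edge weights on a lattice; see [ADH] for a survey. We allow some edges to be impassable.

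Let $d\ge2$ and let $p_c=p_c(d)$ be the bond percolation threshold. Let $F$ be a law on $[0,\infty)$ with $F(0)<p_c$. For $p>p_c$, give the edges of $\mathbb Z^d$ independent weights $\tau_e$ of law $pF+(1-p)\delta_\infty$. Call an edge *open* if its weight is finite, and let $[x]$ be the point of the infinite open cluster nearest to $x$. By [CT], the *time constant*
$$\mu_p:=\lim_{n\to\infty}\frac1n\inf_{\gamma:[0]\to[n\mathbf e_1]}\sum_{e\in\gamma}\tau_e$$
exists in probability. The choice $F=\delta_1$ gives the chemical distance.

Continuity of the time constant is due to Cox and Kesten [CK] for finite weights, and to Garet, Marchand, Procaccia and Théret [GMPT] in general. For $F=\delta_1$, Dembin [De] obtained a log-Lipschitz modulus in $p$, and Cerf and Dembin [CD] removed the logarithm. Can, Nakajima and Nguyen [CNN] proved the Lipschitz bound on $[p_0,1]$, $p_0>p_c$, for every $F$ as above. A continuum analogue is in [DG].

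One cannot take differentiability for granted. The time constant can have corners as a function of a constant added to all weights [SZ, KRS]. The differentiability result of [O] concerns a different variable, the direction, for planar Gamma weights. Our result is the following.

**Theorem 1.1 (Hölder continuous derivative).** *For each $d\ge2$ there is $\alpha=\alpha(d)>0$ with the following property. If $F(0)<p_c$, then $p\mapsto\mu_p$ is continuously differentiable on $(p_c,1)$. Moreover, for $p_c<p_0<p_1<1$ there is $C=C(d,p_0,p_1,F)$ such that*
$$|\mu'_p-\mu'_q|\le C|p-q|^\alpha\qquad\text{for all }p,q\in[p_0,p_1].$$

The law $F$ may have atoms and needs no moments. The range of $p$ includes the values at which edges of minimal weight percolate in the oriented sense. Our exponent is small, and we obtain neither a second derivative nor differentiability at $p=1$.

### 1.2. Outline of the proof

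As in [CNN], we truncate the weights and apply Russo's formula. That paper bounds the resulting sum of influences by $Cn$. We need its asymptotics.

**Step 1 (Influences are local).** Closing an edge of the geodesic usually changes the geodesic only nearby. To see this, we condition on the geodesic and leave free a few edges on it, each of which is fast or slow. Their states form a binary sequence subject to upper bounds on its partial sums. An entropy argument shows that these sums have polynomially large fluctuations, so a long competing route is rarely almost optimal.

**Step 2 (Local averages converge).** At a positive fraction of scales we build a bottleneck, inside which all fast geodesics coincide. Every long geodesic passes through a positive density of bottlenecks. Each such scale therefore shrinks, by a fixed factor, the range of possible averages of a local observable along geodesics.

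Several tools are borrowed. The entropy inequality is from [HKS, Sl]. The coarse graining follows Kesten [Ke], and the local modifications follow van den Berg and Kesten [BK]. Lemma B.2 is in the spirit of Chayes's work on critical FPP [Ch]. Record scales appear in [BSS], and the BK inequality is used to make geodesics meet in [BHS]. The iteration in Step 2 is De Giorgi's decay of oscillation.

### 1.3. Notation

- *Environment.* Fix $p_0,p_1$. All estimates are uniform in $p\in[p_0,p_1]$. Each edge has, independently, a state (open or closed), a value $t_e$ of law $F$, and a label uniform on $(1,2)$. We have $\tau_e=t_e$ if $e$ is open. Put $a=\inf\operatorname{supp}F$ and $\Lambda_r(x)=x+[-r,r]^d$.

- *Truncation.* $L$ is a large parameter and $M=A\log L$, with $A$ a large constant. From now on $T$ and $\mu$ denote the passage time and time constant of the weights $\tau_e\wedge M$. An edge is *heavy* if $\tau_e\ge M$.

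- *Paths.* Paths are self-avoiding, and walks need not be. The *advance* $h(\gamma)$ is the increment of the first coordinate along $\gamma$. Put $\hat T(\gamma)=T(\gamma)-\mu h(\gamma)$, and call $-\hat T(\gamma)$ the *gain*. A *geodesic* minimizes $T$, with ties broken by the least sum of labels. Geodesics are a.s. unique, and their subpaths are geodesics.

- *Slabs.* *Layer* $t$ is $\{x_1=t\}$. The *slab* $(s,t)$ consists of the edges whose midpoint has first coordinate in $(s,t)$. A *crossing* is a path in the slab from layer $s$ to layer $t$. The *first crossing* by a longer path ends at its first visit to layer $t$. Let $\gamma_n$ be the geodesic of the slab $(0,n)$ from $0$ to $n\mathbf e_1$, and let $T_n=T(\gamma_n)$.

- *Constants.* $c,C$ depend only on $d$, while $c_F,C_F$ may also depend on $F,p_0,p_1$. Statements hold for $A$ large and then $L$ large, and no exponent depends on $A$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability below any prescribed negative power of $L$.

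- *Norm.* $\|X\|=\inf\{s:\mathbb Ee^{|X|/s}\le2\}$. Taking the maximum of $k\ge2$ variables costs a factor $C\log k$ in this norm.

### 1.4. Organization

Section 2 states the ingredients, and Section 3 deduces Theorem 1.1. Appendices A and B treat truncation and coarse graining. Step 1 occupies Appendices C and D, and Step 2 occupies Appendix E.

## 2. Main ingredients of proof

### 2.1. Standard estimates

We use the FKG and BK inequalities and the following three facts.

**(P1)** [Ke, Proposition 5.8]. The probability that some path from $0$ with at least $m$ edges has time at most $c_Fm$ is at most $C_Fe^{-c_Fm}$.

We have $a+c_F\le\mu\le C_F$. For $a=0$ the lower bound follows from (P1). For $a>0$, consider the paths from $0$ to layer $n$ with at most $(1+\eta)n$ edges. Their exponential growth rate tends to $0$ with $\eta$, so for small $\eta$ they all contain $(1-p_1)n/2$ closed edges with high probability.

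**(P2)** Cut $\gamma$ into consecutive pieces of $m$ edges, and let $V_m(\gamma)$ be the sum of $|h|$ over the pieces. Then
$$\mathbb P\big(\exists\gamma\text{ from }0:\ |\gamma|\le N,\ T(\gamma)\le\mu V_m(\gamma)-t\big)\le C(2m+1)^{d\lceil N/m\rceil}e^{-ct^2/(M^2N)}.$$
Indeed, fix the endpoints of the pieces. The least time is then a concave $\sqrt N$-Lipschitz function of the weights, with mean at least $\mu V_m$, so Talagrand's inequality [Ta] applies.

**(P3)** [AP], [CNN, Lemmas 3.1, 3.2, B.1]. Call $e$ *light* if $\tau_e\le C_F$, for a suitable $C_F$. The light edges have an infinite cluster $\mathcal C$. Given $x,y,r$, the following hold with probability at least $1-C_Fe^{-c_Fr}$:

- $\Lambda_r(x)$ meets $\mathcal C$;
- every open path from $x$ of diameter at least $r$ meets $\mathcal C$;
- if $x,y\in\mathcal C$, a light path with at most $C_F(\|x-y\|_1+r)$ edges joins them.

By (P1) and (P2), w.o.p. all paths in a box of size polynomial in $L$ satisfy
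$$|\gamma|\le C_F(T(\gamma)+M),\qquad \hat T(\gamma)\ge-M^2|\gamma|^{1/2}.\tag{2.1}$$
In particular, if $R$ is at least a fixed power of $L$, no walk there with advance at most $20R$ gains more than $R^{0.6}$.

### 2.2. Approximation of the time constant

Call $e$ *spoilt* if it is heavy and lies on a walk with the following properties. The walk stays in $\Lambda_{M^3}(e)$ and has both ends on the boundary of that box. Its time exceeds by at most $1$ the passage time between its ends inside $\Lambda_{M^4}(e)$.

**Lemma 2.1.** *We have $\mathbb P(e\text{ is spoilt})+|\mu_p-\mu|\le C_Fe^{-c_FM}$.*

**Lemma 2.2.** *For fixed $B$ and all $n\ge L^{1/B}$, we have $\|(T_n-\mu n)_+\|\le n^{0.68}$.*

### 2.3. Local observables along geodesics

An *observable of range $\rho$* assigns a number $\varphi_t(\gamma)\in[0,1]$ to a crossing $\gamma$ of $(s,s')$ and a layer $t\in[s+\rho,s'-\rho]$. It is a fixed measurable function of two things, both seen from the first vertex of $\gamma$ in layer $t$: the $\rho$ preceding and $\rho$ following edges of $\gamma$, and the environment at distance less than $\rho$. Put $\Phi(\gamma)=\sum_t\varphi_t(\gamma)$.

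Let $\nabla_e$ denote the increase of a passage time when $e$ is closed.

**Proposition 2.3 (Locality).** *Let $0<\zeta\le1/10$ and $B\ge1$. There are $\chi'=\chi'(d,\zeta,B)>0$ and an observable of range $L^{4\zeta}$ such that, for $\sqrt L\le n\le L^B$,*
$$\Big|\mathbb E\sum_e\nabla_eT_n-L^{2\zeta}\,\mathbb E\Phi(\gamma_n)\Big|\le nL^{-\chi'}.$$

**Proposition 2.4 (Convergence of averages).** *There are $\chi=\chi(d)>0$ and an integer $n_1\in[cL,L]$, independent of $p$, with the following property. For each $p$ and each observable of range at most $L^\chi$, there is a number $\bar\varphi$ such that*
$$|\mathbb E\Phi(\gamma_n)/n-\bar\varphi|\le L^{-\chi}\qquad\text{for all multiples $n$ of $n_1$}.$$

## 3. Regularity of the time constant: Proof of Theorem 1.1

Put $f_n(p)=\mathbb ET_n/n$. Since $T_n\le Mn$, (P1) shows that an edge at distance $r\ge C_FMn$ from the origin affects $T_n$ with probability exponentially small in $r$. Hence Russo's formula passes to infinite volume and may be applied twice. It gives
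$$f_n'(p)=-\frac1{pn}\,\mathbb E\sum_e\nabla_eT_n,\qquad |f_n''|\le C_FM(Mn)^{2d}.$$

Take $\zeta=\min(\chi/4,1/10)$ and $B=20d$. Let $n_2$ be the largest multiple of $n_1$ not exceeding $L^B$. Propositions 2.3 and 2.4 give $\chi_0=\chi_0(d)\in(0,1)$ such that, on $[p_0,p_1]$,
$$|f'_{n_1}-f'_{n_2}|\le L^{-\chi_0}.$$
Lemmas 2.1 and 2.2 and the bound $\mathbb ET_n\ge\mu n$ give $|f_{n_2}(p)-\mu_p|\le L^{-6d}$. Also $|f''_{n_1}|\le L^{3d}$.

Given a small $\xi>0$, choose $L=\xi^{-1/(4d)}$. If $p\pm\xi\in[p_0,p_1]$, then
$$|\mu_{p+\xi}+\mu_{p-\xi}-2\mu_p|\le4L^{-6d}+2\xi L^{-\chi_0}+\xi^2L^{3d}\le7\xi^{1+\alpha},\qquad\alpha=\frac{\chi_0}{4d}.$$
The function $\mu_p$ is continuous [GMPT]. By the classical characterization of Hölder spaces through second differences, it is of class $C^{1,\alpha}$ on compact subintervals of $(p_0,p_1)$. Since $p_0,p_1$ are arbitrary, the theorem follows. ∎

## Appendix A. Truncation: Proof of Lemma 2.1

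Apply (P3) throughout $\Lambda_{M^4}(e)$ with $r=c_0M$, where $c_0$ is small. Suppose that some walk makes $e$ spoilt. Its subwalks are also within $1$ of optimal.

The walk has time at most $C_FM^3$, so it has at most $C_FM^2$ closed edges. On each side of $e$ it therefore has an open stretch of diameter at least $r$, and this stretch meets $\mathcal C$. Consider the excursion from $\mathcal C$ that contains $e$, and let $j\ge1$ be its number of heavy edges. Its ends are at distance at most $Cjr$, so a light path joins them in time $C_Fjr<jM-1$. This contradiction proves the bound on $\mathbb P(e\text{ is spoilt})$.

A heavy edge of a geodesic is spoilt unless it is within $M^3$ of an end. Spoilt edges form a field with dependence range $CM^4$. By the lattice animal bound [CNN, Lemma 2.6], the largest number of spoilt edges on a path of length $N$ from $0$ has mean at most $CNM^{4d}\,\mathbb P(e\text{ is spoilt})^{1/d}$.

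With (P1), this shows that doubling $M$ changes $\mu$ by at most $C_Fe^{-c_FM}$. Sum over successive doublings, using $\mu\to\mu_p$ as $M\to\infty$ [GMPT, Theorem 1.5]. ∎

## Appendix B. Coarse graining: Proof of Lemma 2.2

### B.1. Tame boxes

For $s\in[\mu/2,\mu]$ put $T^s=T-sh$. Let $\Lambda(\ell,w)=[-\ell,\ell]\times[-w,w]^{d-1}$. Its translates by $\ell\mathbb Z\times w\mathbb Z^{d-1}$ are called *cells*.

Cut a path into *legs*: a leg started at $x$ ends on reaching the boundary of $x+\Lambda(\ell,w)$. It is *lateral* if a transversal coordinate has changed by $w$, and *forward* or *backward* otherwise. Let $m(\gamma)$ be the number of complete legs.

We will fix constants $A_0$ and $\varepsilon_0$ depending only on $d$. The triple $(\ell,w,\sigma)$ is *$s$-tame* if $M\le\sigma\le s\ell/A_0$ and

- **(T1)** $\mathbb P(\text{some path in }\Lambda(2\ell,2w)\text{ has }T^s\le-\sigma)\le\varepsilon_0$;
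- **(T2)** $\mathbb P(\text{some lateral leg from }\Lambda(\ell,w)\text{ has }T^s\le A_0\sigma)\le\varepsilon_0$.

A leg is *cheap* if all its subpaths have $T^s\le(A_0+8)\sigma$. The letter $\Theta$ denotes nonnegative variables with $\mathbb Ee^\Theta\le C$.

**Lemma B.1.** *If $(\ell,w,\sigma)$ is $s$-tame, then all paths from $\Lambda(\ell,w)$ satisfy*
$$m(\gamma)\le T^s(\gamma)/\sigma+Ch(\gamma)/\ell+\Theta.$$
*Moreover, either this holds without the term $Ch(\gamma)/\ell$, or a cheap forward leg from $\Lambda(\ell,w)$ exists with probability at least $\varepsilon_0/2$.*

*Proof.* A path with $T^s\le-2i\sigma$ contains $i$ disjoint subpaths with $T^s\le-\sigma$. By BK, such a path exists in $\Lambda(2\ell,2w)$ with probability at most $\varepsilon_0^i$.

For each leg, record its type and a cell containing its start. There are at most $5^d$ choices of cell, given the previous one. Record also which of the intervals
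$$(A_0\sigma,\infty),\qquad(-2\sigma,A_0\sigma],\qquad(-2(i+1)\sigma,-2i\sigma]\quad(i\ge1)$$
contains its value of $T^s$. The legs are edge-disjoint, so BK bounds $\mathbb E\sup_\gamma\exp(m-T^s/\sigma-C_1h/\ell)$ by a sum over records of products.

Each forward leg contributes a factor at most $Ce^{-C_1}$. Each other complete leg contributes at most $Ce^{C_1}(e^{-A_0}+\varepsilon_0)$, because backward legs have $T^s\ge A_0\sigma$. The incomplete leg contributes a bounded factor. Choose $C_1$, and then $A_0$ and $\varepsilon_0$, so that the series converges.

If (T2) also holds for forward legs, the same computation works with $C_1=0$. If it does not, then with probability at least $\varepsilon_0-\varepsilon_0^2$ some forward leg has $T^s\le A_0\sigma$ while no path in $\Lambda(2\ell,2w)$ has $T^s\le-4\sigma$. Such a leg is cheap. ∎

### B.2. From rare connections to typical ones

Let $D^s(x,y)$ be the minimum, over crossings from $x$ to $y$, of the largest value of $T^s$ on an initial segment. It is subadditive along points in increasing layers. Write $D=D^\mu$.

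**Lemma B.2.** *Let $\Lambda,\Lambda'$ be finite sets inside the slab $(x_1,y_1)$, and let $b\ge M$. Suppose that with probability at least $q$ the slab contains a path from $\Lambda$ to $\Lambda'$ all of whose subpaths have $T^s\le b$. Then*
$$D^s(x,y)\le\max_{\Lambda}D^s(x,\cdot)+\max_{\Lambda'}D^s(\cdot,y)+W,\qquad\|W\|\le Cb/q.$$

*Proof.* Let $\mathcal R_t$ be the set of vertices reached from $x$ by a path in the slab whose initial segments all have $T^s\le t$. This set is a.s. finite, and it is found by revealing only the edges that touch it.

Suppose $\mathcal R_t$ contains $\Lambda$ and misses $\Lambda'$. A path as in the hypothesis, after its last visit to $\mathcal R_t$, uses one revealed edge and then only unrevealed ones. So the unrevealed edges contain such a final segment with conditional probability at least $q$. In that case $\mathcal R_{t+3b}$ meets $\Lambda'$.

The number of increments of size $3b$ needed is thus dominated by a geometric variable of parameter $q$. ∎

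### B.3. A sequence of scales

Take $s=\mu$. Fix $\beta\in(0,1/10]$, and let $K$ be a power of $3$, large in terms of $d$ and $\beta$. Let $\ell_0$ be at least a fixed power of $L$, and put $\ell_j=K^j\ell_0$.

Let $w(\ell,\sigma)$ be the least integer $w\ge1$ satisfying (T2). It is nondecreasing in both variables. Let $\sigma_j$ be the least number $\sigma=2^i\ell_0^{2/3}$, $i\ge0$, for which $(\ell_j,w(\ell_j,\sigma),\sigma)$ satisfies (T1). Put $w_j=w(\ell_j,\sigma_j)$.

The sequences $\sigma_j$ and $w_j$ are nondecreasing. By (P1) and (P2), $\sigma_j\le2\ell_j^{2/3}$ and $w_j\le C_F\ell_j$. In particular $(\ell_j,w_j,\sigma_j)$ is tame.

A *connector* of level $j$ is a pair $(x,y)$ with
$$y-x\in[20d\ell_j,80d\ell_j]\times[-4w_j,4w_j]^{d-1},$$
and its *cost* is $D(x,y)$. Let $g_j$ be the norm of the largest cost of a connector starting in $\Lambda(\ell_j,w_j)$. Then $g_0\le C_FM\ell_0$.

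**Lemma B.3.** *We have $\sigma_{j+1}\le CK\sigma_j$, $w_{j+1}\le CKw_j$, and*
$$g_j\le K^{\beta j/20}g_0+K^C\sum_{i\le j}K^{\beta(j-i)/20}\sigma_i.\tag{B.1}$$

*Proof.* Lemma B.1 and a union bound over starting cells give
$$w(k\ell_j,\sigma)\le C(k+\sigma/\sigma_j)w_j\qquad(k\ge1).\tag{B.2}$$
They also give (T1) at length $K\ell_j$ for $\sigma$ of order $CK\sigma_j$. This proves the first two claims.

At level $j+1$ the first alternative of Lemma B.1 is impossible, since $T(0,n\mathbf e_1)=\mu n+o(n)$. So a cheap forward leg exists with probability at least $\varepsilon_0/2$. If $w_{j+1}>1$, its minimality likewise gives a cheap lateral leg of width $w_{j+1}-1$. A cheap leg retreats by at most $C\sigma_{j+1}/\mu\le\ell_j$ layers.

Stop such a leg when its relevant coordinate has changed by a prescribed amount. With probability at least $K^{-C}$ it then joins two fixed cells of level $j$. Apply Lemma B.2, with $x$ and $y$ at distance $40d\ell_j$ before and after their centres. We obtain vectors $z$ with
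$$0<z_1\le\ell_{j+1}+C\ell_j,\qquad\|D(0,z)\|\le2g_j+K^C\sigma_{j+1}.$$
We may prescribe either $z_1\le\ell_{j+1}$ up to an error $C\ell_j$, or one transversal coordinate, of size at most $w_{j+1}$, up to an error $Cw_j$. Following $z$ by a suitable mirror image of $z$ cancels the other transversal coordinates.

Hence the displacement of any connector of level $j+1$ is a sum of boundedly many such vectors and boundedly many displacements of connectors of level $j$. Join the two ends to cell centres by connectors of level $j$, and take a maximum over $K^C$ cells. This gives
$$g_{j+1}\le C(\log K)g_j+K^C\sigma_{j+1},$$
and (B.1) follows for large $K$. ∎

*Proof of Lemma 2.2.* Take $\ell_0=\lfloor\sqrt n\rfloor$ and the largest $j$ with $40d\ell_j\le n$. At most $K$ connectors join $0$ to $n\mathbf e_1$, and (B.1) gives $g_j\le K^Cn^{2/3}$. ∎

## Appendix C. Binary sequences with interval constraints

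This appendix does not involve percolation. Fix $z>0$ and integers $c_{uv}\ge0$ for $0\le u<v\le N$. We consider integer sequences $S=(S_0,\dots,S_N)$ up to an additive constant, and give $S$ the weight $z^{S_N-S_0}$.

Call $S$ *admissible* on an interval if its increments there are $0$ or $1$ and $S_v-S_u\le c_{uv}$ for all $u<v$ in it. Let $Z$ be the total weight of the sequences admissible on $[0,N]$, and let $\nu$ be the corresponding probability law. For $s\le t$, let $Z_{st}$ be the total weight of the sequences admissible on each of $[0,s]$, $[s,t]$ and $[t,N]$.

The standard deviation $\operatorname{sd}(u,v)$ of $S_v-S_u$ under $\nu$ is a pseudometric. Distances and diameters below refer to it.

**Lemma C.1.**

(a) *Under $\nu$, each value of $S_v-S_u$ has probability at most $C/\operatorname{sd}(u,v)$.*

(b) *For $s<t$ and every integer $y\ge1$,*
$$\nu\big(S_v-S_u>c_{uv}-y\text{ for some }u\le s,\ v\ge t\big)\le\frac{Cy\log(16Z_{st}/Z)}{\operatorname{sd}(s,t)}.$$

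(c) *For each $\theta>0$ there is $C_\theta$ such that every set $U$ of indices $u$ with $\nu(S_{u+1}>S_u)\ge1/2$ satisfies*
$$\sum_{u\in U}(Z/Z_{uu})^\theta\le\big((2+z)(2+\operatorname{diam}U)\big)^{C_\theta}.$$

### C.1. The entropy inequality

For a random sequence put $\mathcal H(S)=H(S)+\mathbb E(S_N-S_0)\log z$, where $H$ is Shannon entropy. The maximum of $\mathcal H$ over laws on a family of sequences is the logarithm of the weight of the family.

We use [Sl, Theorem 1.4], which is the dual form of [HKS, Theorem 1.3]. Let $O:\mathbb Z^N\times\mathbb Z^N\to\mathbb Z^N$ act coordinatewise, be nondecreasing in both arguments, and commute with translations. Then any two finitely supported laws have a coupling $(S,S')$ for which
$$H(O(S,S'))+H(S+S'-O(S,S'))\ge H(S)+H(S').\tag{C.1}$$
The same inequality then holds for $\mathcal H$. We apply it to two operations.

The *midpoint* operation produces $\lfloor(S+S')/2\rfloor$ and $\lceil(S+S')/2\rceil$. It preserves every integer bound on a difference $S_v-S_u$ that the two sequences satisfy on average.

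The *transfer* of an integer amount $x$ on $[s,t]$ produces $S+\phi$ and $S'-\phi$. For $u\in[s,t]$, the number $\phi_u$ is $(S'_u-S'_s)-(S_u-S_s)$ truncated to $[0,x]$. We put $\phi=0$ before $s$ and $\phi=\phi_t$ after $t$. This operation is coordinatewise in the variables $S_u-S_s$ for $u\le t$ and $S_u-S_t$ for $u>t$.

If $S_s=S'_s$, the two outputs of a transfer equal $\max(S,\min(S',S+x))$ and $\min(S',\max(S,S'-x))$ on $[s,t]$. So a transfer preserves admissibility on each of the three intervals. If $S'$ is admissible on $[0,N]$, then so is $S'-\phi$, provided that $t=N$ or $\phi_t=x$.

### C.2. Proof of Lemma C.1

**Proof of (a).** The midpoint operation, with $S_u=S'_u=0$, shows that $S_v-S_u$ has a log-concave law. The bound is standard for such laws.

**Proof of (b).** Let $Z(y)$ be the total weight after lowering by $y$ all the bounds $c_{uv}$ with $u\le s$ and $v\ge t$. The midpoint operation shows that $Z(y)$ is log-concave in $y$.

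Let $x$ be the distance between the quartiles of $S_t-S_s$. By (a) we may assume $x\ge c\operatorname{sd}(s,t)\ge y$, since otherwise the claim is trivial. Condition $S\sim\nu$ to have $S_t-S_s$ at most the lower quartile. Condition $S'\sim\nu$ to have it at least the upper quartile. Transferring $x$ on $[s,t]$ then gives $\phi_t=x$, so $Z_{st}Z(x)\ge Z^2/16$. Log-concavity yields
$$Z(y)/Z\ge(Z/16Z_{st})^{y/x},$$
which proves (b).

**Proof of (c).** Write $X_u=S_u-\mathbb E_\nu S_u$. Given a set $V$ of $4^n$ indices, split it repeatedly into four consecutive parts of equal size. A resulting *block* $Q$ has quarters $Q_1,\dots,Q_4$. The index $i$ will be uniform in $V$.

*Step 1: a downward jump reveals its position.* Suppose $\operatorname{diam}V\le r$, and let $S\sim\nu$ be independent of $i$. Let $\phi$ be random, with $0\le\phi\le x$, with $\phi=0$ on $[0,i]$, and with $S-\phi$ admissible. Suppose that
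$$\mathbb E[\operatorname{avg}_{Q_3}\phi\mid i\in Q_2]\ge c_0x$$
for all blocks with $|Q|\ge16$. We claim that
$$\log Z-\mathcal H(S-\phi\mid i)\ge cc_0^2(n-1)-Cr^2/x^2.\tag{C.2}$$

The left side is at least the mutual information between $i$ and $S-\phi$. Put $W_Q=\operatorname{avg}_{Q_3}X-\operatorname{avg}_{Q_1}X$. Subtracting $\phi$ lowers this statistic by $\operatorname{avg}_{Q_3}\phi$ if $i\in Q_2$, and leaves it unchanged if $i\in Q_4$. Test with the function $\min(|\cdot|/x,1)$. The laws of $S-\phi$ in these two cases are then at total variation distance at least $c_0-2\mathbb E|W_Q|/x$.

By Pinsker's inequality, given $i\in Q$, the information about the quarter containing $i$ is at least $cc_0^2-C\mathbb EW_Q^2/x^2$. Average over the blocks of each size, and sum over sizes by the chain rule. By orthogonality of martingale differences, the averages of $\mathbb EW_Q^2$ sum to at most $Cr^2$. This proves (C.2).

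*Step 2: room at a cut yields entropy.* Let $\mathcal E_u(x)$ be the maximum of $\mathcal H(S+\phi)-\log Z$ over random pairs satisfying
$$S\sim\nu,\qquad0\le\phi\le x,\qquad\phi=0\text{ on }[0,u],\qquad S+\phi\text{ admissible on }[u,N].$$
It is nondecreasing in $x$, and $0\le\mathcal E_u(x)\le\log(Z_{uu}/Z)$.

Suppose the mutual distances in $V$ lie in $[r/4,r]$, with $r\ge r_0(\theta)$. We claim that, for an absolute constant $c_0$,
$$\operatorname{avg}_{u\in V}\big[\mathcal E_u(c_0r)-\mathcal E_u(c_0r/2)\big]\ge4n/\theta-C_\theta.\tag{C.3}$$

Take $S\sim\nu$ independent of $i$. For blocks with $|Q|\ge16$ and $i\in Q_2$, put $Y_Q=\operatorname{avg}_{Q_3}X-X_i$. Let $\xi$ be the list of the signs of these variables. It has at most $n$ entries. By (a), $\mathbb E|X_u-X_v|\ge cr$ for distinct $u,v\in V$. The triangle inequality then gives $\mathbb E[|Y_Q|\mid i\in Q_2]\ge cr$.

Let $S'\sim\nu$ be independent of $(i,\xi)$, but otherwise coupled to $S$ in any way. Put $J_u=(S'_u-S'_i)-(S_u-S_i)$. Given $i\in Q_2$, these variables have mean zero and second moment at most $4r^2$. Multiplying by the sign of $Y_Q$ shows that $\operatorname{avg}_{Q_3}\mathbb E|J_u|\ge cr$. Hence, for an absolute $c_0>0$,
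$$\operatorname{avg}_{u\in Q_3}\mathbb P(J_u\ge c_0r\mid i\in Q_2)\ge c_0.$$

Let $k$ be a large integer depending on $\theta$, and put $x=\lfloor c_0r/2k\rfloor$. Start from $S^0=S+\phi$ attaining $\mathcal E_i(c_0r/2)$. To pass from $S^l$ to $S^{l+1}$, condition on $(i,\xi)$, couple $S^l$ with a sample $S'$ of $\nu$ as in (C.1), and transfer $x$ on $[i,N]$.

For $l<k$ we have $S^l\le S+c_0r-x$. So the amount transferred at $u>i$ equals $x$ whenever $J_u\ge c_0r$, and Step 1 applies to $S'$. By (C.1) and (C.2), each transfer increases $\mathcal H(S^l\mid i,\xi)$ by at least $cn-Ck^2$. Conditioning on $\xi$ costs at most $n\log2$, and this cost is paid only once. Since $S\le S^k\le S+c_0r$, we obtain (C.3) for $k$ large.

*Step 3: induction on the diameter.* Let $\Sigma(r)$ be the largest value of $\sum_{u\in U}e^{-\theta\mathcal E_u(c_0r)}$ over sets $U$ as in (c) with diameter at most $r$.

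Suppose first that $r\le r_0$. Apply Step 1 to a subset $V\subset U$ with $|V|\ge|U|/4$, taking $x=1$ and $\phi_u=(S_{i+1}-S_i)\mathbf 1_{u>i}$. Given $i$, the law of $S-\phi$ has density at most $1+z$ with respect to $\nu$. So the left side of (C.2) is at most $\log(1+z)$. This bounds $|U|$, and gives $\Sigma(r)\le C_\theta(1+z)^C$.

Now let $r>r_0$. Choose $u_1,u_2,\dots$ in $U$ greedily: take a remaining point where $\mathcal E_u(c_0r)-\mathcal E_u(c_0r/2)$ is smallest, and remove the ball of radius $r/4$ around it. By (C.3), this difference is at least $(2/\theta)\log l-C_\theta$ at $u_l$, and hence on the whole $l$-th removed set. Therefore
$$\Sigma(r)\le C_\theta\sum_l l^{-2}\,\Sigma(r/2).$$
Iterating proves (c). ∎

## Appendix D. Locality of influences: Proof of Proposition 2.3

In this appendix, multiplicative constants may depend on $F,p_0,p_1,A,B$. Exponents depend only on $d$ and $B$. We assume $L^{1/B}\le R\le n^{0.9}$ and $n\le L^B$.

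A walk from $0$ to $n\mathbf e_1$ in the slab $(0,n)$ is *near-optimal* if its time is at most $T_n+M$. Let $\mathcal N$ be the set of vertices on such walks. For $x\in\mathcal N$, let $\hat T(x)$ be the value of $\hat T$ on the geodesic from $0$ to $x$ in this slab. On a segment of a near-optimal walk, $\hat T$ differs by at most $M$ from the increment of $\hat T(x)$.

Let $\mathcal W$ consist of the following near-optimal walks:

- for $x\in\mathcal N$, the concatenation of the geodesics from $0$ to $x$ and from $x$ to $n\mathbf e_1$;
- for each edge $e$, the geodesic $\gamma^e$ obtained when $e$ is closed.

The family $\mathcal W$ contains $\gamma_n$, and w.o.p. it has polynomially many members.

Let $I$ be a slab of thickness $R$, at distance at least $MR$ from layers $0$ and $n$. Call $I$ *flat* if $\hat T(x)$ varies by at most $R^{0.9}$ over the points of $\mathcal N$ in $I$, including its two faces. No near-optimal walk crosses a flat slab backwards.

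Call $I$ *screening* if it is flat and some walk from $0$ to $n\mathbf e_1$ of time at most $T_n+R^{-1/50}$ has the following property. One of its crossings of $I$ contains subpaths $\pi_1,\pi_2$, in this order, such that every walk of $\mathcal W$ meets both, and $|\hat T(\pi_1)|\ge R^\kappa$.

**Proposition D.1.** *For some $\kappa=\kappa(d,B)>0$, we have $\mathbb P(I\text{ is flat but not screening})\le R^{-\kappa}$.*

### D.1. Fast and slow edges

Call $e=\{x,x+\mathbf e_1\}$ *special* if $x\in5\mathbb Z^d$. Its *detour* is the path $x,\ x+\mathbf e_2,\ x+\mathbf e_1+\mathbf e_2,\ x+\mathbf e_1$. Its *patch* consists of $e$ and all edges at the two inner vertices of the detour. Different patches are disjoint.

If $F$ has a positive atom, let $b$ be one. Otherwise choose $b>0$ with $F([0,b))>0$ and $F([b,2b])>0$. Put $\delta=R^{-1/20}$. A special edge $e$ is a *candidate* if:

- the three detour edges are open, and the other edges at the inner vertices are closed;
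- $t_e$ and the three detour weights lie in $[b,2b]$;
- the time $u_e$ of the detour satisfies $u_e-t_e\in[\Delta,\Delta+\delta]$.

Choose $\Delta\in[b,5b]$ to maximize the probability $q$ of being a candidate. Then $q\ge c\delta$, and $q\ge c$ if $F$ has a positive atom. A candidate is *fast* if it is open, and *slow* if it is closed.

**Lemma D.2.** *Fix $\varepsilon\in(0,1/100)$. W.o.p. the following hold in any fixed box of polynomial size.*

(a) *Every path $\gamma$ uses at least $qR^{-\varepsilon}h(\gamma)-\hat T(\gamma)-R^{0.6}$ middle edges of detours of slow candidates.*

(b) *A path with at most $MR$ edges, whose time is within $M$ of the passage time between its ends, uses at most $qR^{1+\varepsilon/2}$ fast candidates.*

*Proof.* Put $\eta_0=M^{-5d}$. Define $T^-$ by subtracting $\eta_0$ from the weights of fast candidates. Define $T^+$ by adding $\eta_0$ to the middle edges in (a).

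Treat each patch as one coordinate. Talagrand's inequality and (P1) show that the times $T,T^\pm$ over a distance $k$, to a point or to a layer, are w.o.p. within $M^C\sqrt k$ of their means.

*Proof of (b).* Let $\gamma^-$ be the $T^-$-geodesic between two given points. We claim that
$$\mathbb P(e\in\gamma^-,\ e\text{ is a fast candidate})\le Cq\,\mathbb P(e\in\gamma^-).$$
This is trivial if $q\ge c$. Otherwise, fix the labels and everything outside the patch. Suppose the event on the left occurs for some configuration of the patch. Then $\gamma^-$ remains the geodesic whenever its edges in the patch have weight at most $b-\eta_0$ and the other edges of the patch are closed. This has probability at least $c$, which proves the claim.

Hence $\mathbb E(T-T^-)\le C\eta_0qM^2R$ for points at distance at most $MR$. A path as in (b) uses at most $(M+T-T^-)/\eta_0$ fast candidates, so concentration proves (b).

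*Proof of (a).* Let $T_k^+$ be the $T^+$-time from $0$ to layer $k$. It suffices to find $k\asymp\sqrt R$ such that the geodesic for $T_k^+$ uses at least $qR^{-\varepsilon/2}k$ penalized edges on average.

Indeed, (2.1) then gives $\mathbb ET^+_k\ge(\mu+2qR^{-\varepsilon})k$. By concentration, w.o.p. every path in the box with advance $k$ has $T^+\ge(\mu+qR^{-\varepsilon})k$. Cutting $\gamma$ into pieces of advance $k$ proves (a).

*A local modification.* Let $a'>a$ and $r\le M$. A *corridor* for a special edge $e$ is a path with at most $Cr$ edges that contains the detour of $e$ and has its ends $u,v$ off the detour. Call $e$ *promising* if it has a corridor $\pi$, at distance at least $M^5$ from $0$ and from layer $k$, with the following property. There are paths from $0$ to $u$ and from $v$ to layer $k$ that avoid the inner vertices of $\pi$ and have total $T^+$-time at most
$$T_k^+-a'|\pi|-6b-3.$$

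Resample all edges at the inner vertices of $\pi$. With probability at least $qc^r$, where $c$ depends on $a'$, the following happens: $e$ becomes a slow candidate, the rest of $\pi$ gets weights at most $a'$, and all other resampled edges are closed. The penalties change by at most $1$ in total. So the new geodesic must use an edge of $\pi$. Unless some edge is spoilt, it then uses all of $\pi$.

There are at most $C^r$ corridors for $e$. Up to a negligible error, the geodesic therefore uses the penalized edge of $e$ with probability at least $qc^r\,\mathbb P(e\text{ is promising})$. It remains to find $k/M^C$ promising edges on average, for parameters satisfying $c^r\ge R^{-\varepsilon/4}$.

Let $r_*=5\lfloor\varepsilon'\log L\rfloor$, with $\varepsilon'$ small. By Lemma 2.2 and (2.1), $|\mathbb ET_k^+-\mu k|\le C\eta_0k$ for $k\asymp\sqrt R$. So some $k\in[\sqrt R,2\sqrt R]$ satisfies
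$$\mathbb ET^+_{k+r_*}-\mathbb ET^+_k\ge\mu r_*-1.\tag{D.1}$$
Let $\gamma$ be the geodesic for $T_k^+$. W.o.p. $T(\gamma)\le(\mu+o(1))k$ and $|\gamma|\le Ck$.

Fix $\eta>0$ small in terms of $\varepsilon'$, and then a large constant $m$. Apply (P2) at a fixed large truncation level, whose time constant is close to $\mu$ by Lemma 2.1. It gives $V_m(\gamma)\le(1+\eta)k$ w.o.p.

Define the *excess* of a path from $x$ to $y$ as its time minus $a\|x-y\|_1$. The excess can only grow when the path is extended. Cut $\gamma$ into pieces of $m$ edges.

*Case 1: the expected total excess of the pieces is at least $\eta k$.* Then on average at least $c\eta k/(mM)$ pieces have excess at least $c\eta m$. For such a piece starting at $x$, let $u,v$ be the first and last vertices of $\gamma$ in $\Lambda_m(x)$. They are joined in this box by a corridor with at most $\|u-v\|_1+C$ edges.

If $m$ is large and $a'$ is close to $a$, the special edge of this corridor is promising. The only exceptions are $M^C$ pieces near the ends of $\gamma$. Here $r=m$ is a constant, so we are done.

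*Case 2: the expected total excess is less than $\eta k$.* Then $a>0$. The number of edges of $\gamma$ parallel to $\mathbf e_1$ is at most $V_m(\gamma)$ plus the total excess divided by $a$. So $\gamma$ makes at most $C\eta k$ backward steps on average.

Take $t\equiv2\pmod5$ uniformly in $[k/4,k/2]$. Insert $r_*$ fresh layers after layer $t$, shifting the rest of the environment. This cuts no patch. Let $Y$ be the new time to layer $k+r_*$ minus the old time to layer $k$. Let $J$ be the number of edges of $\gamma$ between layers $t$ and $t+1$.

Stretch $\gamma$ by $J$ straight segments across the new layers. By Lemma 2.1, w.o.p. the rest of the stretched path is open, except near its two ends. By (P3), each of its open stretches of diameter $M$ meets $\mathcal C$. So the straight segments can be bypassed by light paths, and $Y\le CMJ$ w.o.p.

Thus $\mathbb E[Y;J>1]\le CM\eta\le(\mu-a)r_*/4$. With (D.1), this shows that
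$$J=1\qquad\text{and}\qquad Y\ge(a+\mu)r_*/2$$
with probability at least $c$. On this event, join the two halves of $\gamma$ by a corridor of $r_*+C$ edges through the new layers. Its special edge is promising for $k+r_*$, with $r=r_*$ and a fixed $a'\le a+(\mu-a)/4$.

The new environment has the original law, and each edge arises from at most $r_*$ values of $t$. So there are $k/M^C$ promising edges on average. Since $a'$ does not depend on $\varepsilon'$, we can choose $\varepsilon'$ so that $c^{r_*}\ge R^{-\varepsilon/4}$. ∎

### D.2. Proof of Proposition D.1

*Step 1: switches.* Put $N=R^{1/50}$ and $\vartheta=10NR^{\varepsilon-1}/q$. In this proof we consider only candidates in the middle half of $I$. Independently *select* each slow one with probability $\vartheta$, and each fast one with probability $\vartheta R^{-3\varepsilon}$.

Define $T^*$ by giving every slow candidate the weight $u_e$, and every selected fast candidate the weight $u_e-\Delta\in[t_e,t_e+\delta]$. Let $\gamma^*$ be the $T^*$-geodesic from $0$ to $n\mathbf e_1$ in the slab $(0,n)$. The selected candidates on $\gamma^*$ are its *switches*. Replacing the slow candidates on $\gamma^*$ by their detours gives a walk $\bar\gamma$ with $T(\bar\gamma)\le T^*(\gamma^*)$.

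Suppose $I$ is flat. A near-optimal path then spends time at most $2\mu R$ between its first and last visits to $I$, so Lemma D.2(b) applies to that portion. By Chernoff's bound, w.o.p. each walk of $\mathcal W$ uses at most $N$ selected fast candidates. Its $T^*$-time thus exceeds its $T$-time by at most $\delta N\le R^{-1/50}$. In particular $T(\bar\gamma)\le T_n+R^{-1/50}$.

By Lemma 2.1, w.o.p. $\bar\gamma$ has no heavy edge in $I$. The labels prevent $\gamma^*$ from following the whole detour of a slow candidate. So $\gamma^*$ avoids the inner vertices of these detours, and $\bar\gamma$ is a path.

Within the first crossing of $I$ by $\gamma^*$, consider the first crossings of the second and third quarters of $I$. By Lemma D.2(a), each contains at least $qR^{1-\varepsilon}/5$ slow candidates. The selection of slow candidates does not affect $\gamma^*$, so w.o.p. each contains at least $N$ slow switches.

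Unselecting a fast switch leaves $\gamma^*$ unchanged. With Lemma D.2(b), this bounds the mean number of fast switches by $CNR^{-3\varepsilon/2}$.

Let $\mathcal G$ be the event that each of the two quarter crossings has at least $N$ slow and at most $N/10$ fast switches. We have shown that
$$\mathbb P(I\text{ is flat},\ \mathcal G^c)\le CR^{-\varepsilon}.$$

*Step 2: the conditional law.* Condition on $\gamma^*$ and on everything except the states of its switches. Let $S_u$ count the slow switches among the first $u$.

A path is the geodesic exactly when none of its segments is improved by a bypass that is otherwise disjoint from the path. Bypasses use no switch. So this condition is a family of upper bounds on the differences $S_v-S_u$. Hence $S$ has a law $\nu$ as in Appendix C, with $z=R^{3\varepsilon}(1-p)/p$. We take $c_{uv}$ to be the largest possible value of $S_v-S_u$.

Suppose $S$ is admissible on $[0,s]$, on $[s,t]$, and after $t$. Cut the path just after switches $s$ and $t$. We claim that each of the three pieces is a geodesic.

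Indeed, a better competitor for a piece contains a subpath that joins a vertex at or before its start to a vertex at or after its end, and uses no switch outside the piece. This subpath would improve the whole path when all the outside switches are made fast. But that configuration is admissible, by our choice of $c_{uv}$.

Given the two cut vertices, only one path consists of three such geodesics. The probability that a given path is $\gamma^*$ is proportional to $Z$, so summing over paths yields
$$\mathbb E\Big[\sum_{s\le t}Z_{st}/Z;\ |\gamma^*|\le n^2\Big]\le Cn^{4d}.$$
At the price of an event of probability $CR^{-\varepsilon}$, we may therefore assume that all $Z_{st}/Z\le n^{5d}$ and that $\nu(\mathcal G)\ge R^{-\varepsilon}$.

*Step 3: conclusion.* We claim that each quarter crossing contains indices $s<t$ with $\operatorname{sd}(s,t)\ge R^{3\kappa}$.

This is clear if its number of slow switches has standard deviation at least $\sqrt N$. Otherwise, Chebyshev's inequality and $\nu(\mathcal G)\ge R^{-\varepsilon}$ show that its mean number of fast switches is at most $N/5$. So at least $N/2$ of its switches are slow with probability at least $1/2$. Apply Lemma C.1(c), with $\theta=\theta(d,B)$ so small that $n^{5d\theta}\le N^{1/4}$. This proves the claim once $\varepsilon$, and then $\kappa$, are small in terms of $d$ and $B$.

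Apply Lemma C.1(b) with $y=\lceil3M/\Delta\rceil$. Except with probability $R^{-2\kappa}$, every bypass over the stretch from switch $s+1$ to switch $t$ loses at least $3M$. A walk from $0$ to $n\mathbf e_1$ that avoids the stretch contains such a bypass. So every walk of $\mathcal W$ meets the stretch.

Let $\pi_1,\pi_2$ be the two corresponding parts of $\bar\gamma$. On $\mathcal G$, the value $\hat T(\pi_1)$ equals $\Delta(S_t-S_s)$ plus a constant, up to an error of $1$. By Lemma C.1(a), $|\hat T(\pi_1)|\ge R^\kappa$ except with probability $CR^{-2\kappa}$. ∎

### D.3. Proof of Proposition 2.3

Increase $B$ so that $B\ge2/\zeta$. Put $R_1=\lfloor n^{0.9}\rfloor$ and $R_{i+1}=\lfloor R_i^{0.9}\rfloor$, and stop at the first term that is at most $L^\zeta$. The number of terms is bounded.

Let $t$ be a uniform layer. Call an event *likely* if it fails with probability at most a negative power of $L$, the power depending only on $d$ and $B$. We show by induction that $(t,t+R_i)$ is likely to be flat, and hence screening. The case $i=1$ holds because w.o.p. $|\hat T(x)|\le n^{0.7}$ on $\mathcal N$, by Lemma 2.2 and (2.1).

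Assume the claim for $R=R_i$. The slabs $I_j=(t+jR,t+(j+1)R)$, $|j|\le3$, are then all likely to be screening. Let $f(t)$ be the value of $\hat T(x)$ at the first vertex of $\gamma_n$ in layer $t$. The difference $f(t+4R)-f(t-2R)$ is at least $-R^{0.6}$. By telescoping, its average over $t$ is at most $CRn^{-0.3}\le CR^{0.7}$. So it is likely to be at most $R^{0.75}$.

In that case, (2.1) gives $|\hat T(x)-f(t-2R)|\le2R^{0.75}$ at all vertices of $\gamma_n$ in $I_{-2},\dots,I_2$.

Now let $x\in\mathcal N$ lie in $I_0$. In $I_{-2}$, the path $\gamma_n$ meets $\pi_1$, and the walk of $\mathcal W$ through $x$ meets $\pi_2$ before reaching $x$. Two applications of (2.1) give $\hat T(x)\ge f(t-2R)-3R^{0.75}$. The slab $I_2$ gives the matching upper bound in the same way. So $(t,t+R_{i+1})$ is flat, which completes the induction.

We now define the observable. Let $\Gamma_t$ be the set of edges of the path between its first visits to layers $t$ and $t+1$. Take the two vertices $\lfloor L^{2\zeta}\rfloor$ steps before and after its first visit to layer $t$. Let $T^{\rm loc}$ be their passage time inside the box of radius $L^{3\zeta}$ around that visit. Put
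$$\varphi_t=\mathbf 1_{|\Gamma_t|\le L^{2\zeta}}\,\min\Big(1,\ L^{-2\zeta}\sum_{e\in\Gamma_t}\nabla_eT^{\rm loc}\Big).$$

Let $R$ be the last $R_i$. Suppose that $I_{-3},\dots,I_2$ are screening, and let $e\in\Gamma_t$. Build a walk as follows:

1. Follow $\gamma_n$ to the subpath $\pi_1$ of $I_{-3}$.
2. Follow the screening walk of $I_{-3}$ to a point of $\gamma^e$ on $\pi_2$.
3. Follow $\gamma^e$ to the subpath $\pi_1$ of $I_2$.
4. Return to $\gamma_n$ along the screening walk of $I_2$.

With $e$ closed, this walk loses at most $2R^{-1/50}$ against $\gamma^e$. By flatness and (2.1), the old and new middle portions have at most $CR$ edges after loops are erased. Hence
$$\nabla_eT_n\le\nabla_eT^{\rm loc}\le\nabla_eT_n+2R^{-1/50},$$
and the two cutoffs in $\varphi_t$ are inactive. The total error from such layers is at most $CnR^{-1/50}$.

Any other layer contributes an error at most $M|\Gamma_t|$. The expected number of such layers is at most $nL^{-2\chi''}$, for some small $\chi''>0$. Put $m=L^{\chi''}$. It remains to treat the pieces with $|\Gamma_t|\ge m$.

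By (2.1), each such piece has $\hat T\ge c|\Gamma_t|$. The complementary segments number at most $Cn/m$, so together they gain at most $CM^2n/\sqrt m$. The long pieces therefore have total length at most $C(n^{0.7}+M^2n/\sqrt m)$. This completes the proof. ∎

## Appendix E. Bottlenecks: Proof of Proposition 2.4

### E.1. Good scales

Use the scales of Section B.3 with $\beta=\min(1,\kappa(d,2))/10$ and $\ell_0=\lfloor L^{\beta/4}\rfloor$. Then $K$ depends only on $d$. Let $J$ be the largest index with $n_1:=40d\ell_J\le L$.

We claim that $\sigma_J\ge L^{3\beta/4}$. Otherwise (B.1) gives $g_J\le L^\beta$. With Lemma B.1, w.o.p. all segments of near-optimal walks to $n_1\mathbf e_1$ then have $|\hat T|\le L^{3\beta}$. A central slab of thickness $\lceil\sqrt L\rceil$ is then flat but not screening, which contradicts Proposition D.1.

Call $j\le J$ *good* if $\sigma_jK^{-\beta j/4}$ is at least $L^{\beta/3}$ and at least all earlier terms of this sequence. The sequence starts below $2L^{\beta/6}$, ends above $L^{\beta/2}$, and grows by a bounded factor at each step. So there are at least $c\log L$ good indices. For each of them, (B.1) gives
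$$g_{j-i}\le CK^{-\beta i/4}\sigma_j\qquad(0\le i\le j).\tag{E.1}$$

Fix a good $j$, and write $\ell=40d\ell_j$, $w=w_j$ and $\sigma=\sigma_j$. Cells, legs and connectors are of level $j$. Put
$$\psi(\lambda)=\sup_n\frac1n\log\mathbb E\max_\gamma e^{-\lambda\hat T(\gamma)},\qquad v(\lambda)=\frac{\psi(\lambda)_+}\lambda,$$
where $\gamma$ runs over the crossings of $(0,n)$ from $0$. The expectations are supermultiplicative, so the supremum is a limit. The function $v$ is nondecreasing, and $v(1/\sigma)\le C\sigma/\ell$ by Lemma B.1.

**Lemma E.1.**

(a) *Let $k\ge2$, $\lambda\le1/\sigma$ and $t>0$. The probability that some path $\gamma$ in $\Lambda(k\ell,k^3w)$ gains at least $v(\lambda)h(\gamma)+t$ is at most $k^Ce^{-\lambda t}$.*

(b) *For every $\varepsilon>0$, we have $v(\lambda)\le\varepsilon\sigma/\ell$ when $\lambda\sigma\le c(d,\varepsilon)$. We also have $\sigma_{j+i}+g_{j+i}\le\varepsilon K^i\sigma$ when $i\ge C(d,\varepsilon)$.*

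(c) *For $k\ge C$, some crossing of $(0,k\ell)$ from $0$ gains at least $ck\sigma$, with probability at least $e^{-Ck}$.*

*Proof.* (a) Such a path has positive advance, so it contains a crossing with the same property. Fix the cells of the two ends of this crossing. Attach connectors of cost at most $C\sigma$ to fixed points before and after these cells. By FKG, this loses at most a factor $4$ in probability. Now apply Markov's inequality with the definition of $\psi$, and sum over the cells.

(b) Fix a small $\xi>0$ and put $\eta=\xi^{2d+1}$. Given $\lambda\le1/\sigma$, let $s=\mu-v(\lambda)$. If $k$ is large in terms of $\lambda\sigma$ and $\eta$, then (a) and Lemma B.1 show that $(k\ell,Ckw,\eta k\sigma)$ is $s$-tame. Consider the two alternatives of Lemma B.1 for this triple.

In the first, use the fact that a crossing of $(0,n)$ has at least $n/(k\ell)-1$ legs. This gives
$$v\big(1/(\eta k\sigma)\big)\le(v(\lambda)-\eta\sigma/\ell)_+.$$

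In the second, a cheap forward leg joins two fixed translates of $\Lambda(\xi k\ell,\xi kw)$ with probability at least $c\xi^{2d}$. Take $x$ and $y$ at distance $3\xi k\ell$ before and after their centres. Chains of $C\xi k$ connectors join $x$ to each point of the first box, and each point of the second box to $y$. The costs within a chain are independent, so the largest cost of a chain has mean at most $C\xi k\sigma$. Lemma B.2 gives
$$v(\lambda)k\ell\le\mathbb ED^s(x,y)\le C\xi k\sigma.$$

The first alternative can occur at most $C/\eta$ times in succession before $v$ vanishes. This proves the claim on $v$. The claim on $\sigma_{j+i}$ now follows from (a) and (B.2). The claim on $g_{j+i}$ follows from the recursion in the proof of Lemma B.3.

(c) By the minimality of $\sigma_j$, with probability at least $\varepsilon_0$ some crossing inside $\Lambda(2\ell_j,2w)$ gains $\sigma/2$. Use (E.1) to choose a constant $i$ with $g_{j-i}\le\sigma/24$. Fix the cells of level $j-i$ that contain the two ends, and attach connectors of that level by FKG.

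We obtain two fixed points, between $c\ell$ and $C\ell$ layers apart, that are joined with gain $\sigma/4$ with probability at least $c$. Concatenate translates of this event, and finish with boundedly many connectors. ∎

### E.2. Construction of a bottleneck

Let $k=k(d)$ be large, with $2k+3$ a power of $3$, and put $\Pi=(2k+3)\ell$. Until $k$ is fixed in the proof of Lemma E.3, the constants $c,C$ do not depend on it.

Divide the slab $(0,\Pi)$ into five slabs of thicknesses $\ell,k\ell,\ell,k\ell,\ell$. The third is the *middle*. The *tube* and the *core* are the parts of $(0,\Pi)$ within distance $k^3w$ and $2k^2w$ of the first axis, respectively.

**Lemma E.2.** *There are a number $X\in[ck,Ck]$ and events $G\subset E$ with the following properties. The event $E$ depends on the core, and $\mathbb P(E)\ge e^{-Ck}$. The event $G$ depends on the tube, and $\mathbb P(G\mid E)\ge2/3$. Call a crossing of $(0,\Pi)$* rapid *if it stays in the tube and gains at least $(2X-2\sqrt k)\sigma$. On $G$:*

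1. *some crossing in the tube from $0$ to $\Pi\mathbf e_1$ gains at least $(2X-\sqrt k)\sigma$;*
2. *all rapid crossings that are geodesics of the tube have the same first crossing of the middle;*
3. *every crossing of the middle in the tube has time at least $\mu\ell/2$.*

*Proof.* Let $e^{-I(x)}$ be the probability that some crossing of the second slab, inside the tube, gains at least $x\sigma$. Let $X$ maximize $C_1kx/(x+k)-I(x)$ over $x\ge0$.

By Lemmas E.1(c) and B.1, the maximum is at least $k$ if $C_1$ is large. Hence $X\ge ck$ and $I(X)\le Ck$. Lemma B.1 gives $I(x)\ge x-Ck$, so $X\le Ck$. Lemma E.1(a),(b) gives $I(X)\ge ck$. By maximality,
$$I(X+\sqrt k)\ge I(X)+c\sqrt k,\qquad I(X-4\sqrt k)\ge I(X)-C\sqrt k.\tag{E.2}$$

By Lemma B.1, a crossing with positive gain and transversal diameter above $k^2w$ exists with probability at most $e^{-ck^2}$. So after a translation we can fix the two end cells, the first on the axis. With probability at least $k^{-C}e^{-I(X)}$, they are joined by a crossing of the second slab that stays in the core and gains $X\sigma$. Let $E$ be the intersection of this event with its mirror image in the fourth slab.

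Given $E$, the following hold inside the tube with probability tending to $1$ as $k\to\infty$:

- No crossing of a long slab gains $(X+\sqrt k)\sigma$. This follows from (E.2).
- No two edge-disjoint crossings of a long slab both gain $(X-4\sqrt k)\sigma$. This follows from BK, (E.2) and $I(X)\ge ck$.
- No crossing of a short slab gains $\sqrt k\sigma/10$. Moreover, all connectors across a short slab with ends in the core are realized in the tube at cost at most $\sqrt k\sigma/10$. This follows from Lemma B.1 and (E.1), since the short slabs are independent of $E$.

Let $G$ be the part of $E$ on which these hold. Properties 1 and 3 follow at once.

Any crossing of a long slab contained in a rapid crossing gains at least $(X-4\sqrt k)\sigma$. So two rapid crossings share an edge in their first crossings of the second slab, and another in their last crossings of the fourth. Two geodesics coincide between these edges, which gives property 2. ∎

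### E.3. Frequency of bottlenecks

Let $G'\subset G$ depend on the tube, with $\mathbb P(G'\mid E)\ge1/3$. Call the slabs $(i\Pi,(i+1)\Pi)$ *periods*. Let $\#(\gamma)$ count the periods in which some subpath of $\gamma$ is a rapid crossing of a translate of the tube where $G'$ occurs.

**Lemma E.3.** *For every $n$, all crossings of $(0,n\Pi)$ starting within $w$ of the origin satisfy*
$$\#(\gamma)\ge cn-C\big(\hat T(\gamma)_+/\sigma+\Theta\big).$$

*Proof.* After $k$, we choose a large integer $r$ and then a small value of $\lambda\sigma$. All three depend only on $d$. Below, $o(\cdot)$ refers to $r\to\infty$, with $L$ and $n$ taken large afterwards.

Let $H_n$ be the minimum of $\hat T+\sigma\#/r$ over the crossings of $(0,n\Pi)$ from $0$, and choose a minimizer by a fixed rule. The sequence $Z_n=\mathbb Ee^{-\lambda H_n}$ is supermultiplicative. So $Z_n\le e^{n\Psi}$, where $\Psi=\lim n^{-1}\log Z_n$.

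It suffices to prove $\Psi\le-c$. The lemma then follows by prepending an independent period, crossed by connectors from a single point.

We may assume $\Psi\ge-\lambda\sigma$. By Lemma E.1(b), $\Psi\le\Pi\psi(\lambda)\le\lambda\sigma/r$. So there are arbitrarily large $n$ with
$$Z_{n+r}\le e^{2\lambda\sigma}Z_n.\tag{E.3}$$
Let $\mathbb Q_n$ be the law with density $e^{-\lambda H_n}/Z_n$, and let $\gamma$ be the minimizer.

*Step 1: most layers are clean.* Call a layer *clean* if $\gamma$ has at most $\sigma/M$ edges between its first and last visits to it. We show that under $\mathbb Q_n$ the expected fraction of other layers is at most $C_F/M$, for all large $n$.

With $\mathbb Q_n$-probability tending to $1$, we have $\hat T(\gamma)\le H_n\le2n\sigma$. By Cauchy–Schwarz, $\mathbb Q_n(\cdot)\le e^{Ckn}\mathbb P(\cdot)^{1/2}$. Put $m=\lfloor\sqrt\sigma\rfloor$. Then (P1) and (P2) give, with $\mathbb Q_n$-probability tending to $1$,
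$$|\gamma|\le C_Fn\Pi,\qquad V_m(\gamma)\le(1+C_F/M)n\Pi.$$
So the first coordinate, sampled every $m$ steps, has total descent at most $C_Fn\Pi/M$.

Suppose that between two visits to layer $t$ the path moves more than $3m$ away from it. Then the sampled coordinate descends through $[t+m,t+2m]$ or $[t-2m,t-m]$. This happens for at most $C_Fn\Pi/M$ values of $t$. For the remaining layers, the numbers of edges between first and last visits sum to at most $7m|\gamma|$. The claim follows.

*Step 2: inserting a plain slab.* Sample from $\mathbb Q_n$ and choose a uniform layer $t$. Insert there an independent slab of thickness $r\Pi$, shifting the rest of the environment. Let $H'$ be the new minimum, and put $Y=H'-H_n$. By (E.3), $\mathbb Ee^{-\lambda Y}\le e^{2\lambda\sigma}$.

The *axis* will be the line in direction $\mathbf e_1$ through the first vertex of $\gamma$ in layer $t$. Let $D_*$ be the maximum of $D(x,y)$ over points of the new slab within $k^3w$ of the axis with $y_1-x_1\ge k^4\ell$.

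To bound $D_*$, follow the axis by connectors of level $j+i$. For fixed $i$, the end connections cost $O(\sigma\log r)$ in mean, uniformly over $x,y$. Lemma E.1(b) therefore gives $\mathbb ED_*=o(r\sigma)$.

If $t$ is clean, keep $\gamma$ before its first visit and after its last visit to layer $t$, and join the two parts across the new slab. This gives $Y\le D_*+3\sigma$. The inequality $e^{-y}\ge1-y$ and Step 1 now show that $\mathbb E[Y_-;\,t\text{ clean}]=o(r\sigma)$. Hence
$$H'\ge H_n-o(r\sigma)\qquad\text{with probability }1-o(1).\tag{E.4}$$

*Step 3: inserting a planted slab.* Consider the periods of the new slab at distance at least $\ell$ from its faces. There are at least $r-3$ of them. In each, condition the tube around the axis on $G'$. Let $H''$ and $\gamma''$ be the resulting minimum and minimizer. By Lemma E.2(1), with probability $1-o(1)$,
$$H''\le H_n-(2X-\sqrt k-o(1))r\sigma.\tag{E.5}$$

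Put $p_*=\mathbb P(G')\ge e^{-Ck}$. On the event $H''\le H_n$, (E.3) gives, for each $t$,
$$\text{law of the planted environment}\le10\,p_*^{-r}\,\mathbb Q_{n+r}.\tag{E.6}$$
Couple the two insertions as follows. To obtain the plain slab, keep each planted tube independently with probability $p_*$, and otherwise resample it conditionally on the complement of $G'$.

Suppose $\gamma''$ uses at most $k^4$ planted tubes. They are all kept with conditional probability at least $p_*^{k^4}$, and then $H'\le H''+2\sigma$. By (E.4) and (E.5), this supposition has probability $o(1)$.

So let $u,v$ be the points where $\gamma''$ first enters and last leaves the planted tubes, and assume that it uses more than $k^4$ of them. If $v_1-u_1<k^4\ell$, the path retreats by $\ell$ layers within the new slab. Then at least $\ell-1$ layers there are not clean. By Step 1 and (E.6), the probability of this tends to $0$ as $L\to\infty$.

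Otherwise, in the plain environment we can replace the part of $\gamma''$ from $u$ to $v$ at cost $D_*$. By (E.4) and (E.5), with probability $1-o(1)$,
$$\text{the part of $\gamma''$ from $u$ to $v$ gains at least }(2X-\tfrac54\sqrt k)r\sigma.\tag{E.7}$$

*Step 4: this gain requires a rapid crossing.* Choose $c_0\le1$, independent of $k$, such that $v(c_0/\sigma)\Pi\le X\sigma$. Consider the crossings of one planted period that start in a given cell and are not rapid crossings of its tube. We claim that they satisfy
$$\mathbb E\sup e^{-c_0\hat T/\sigma}\le Ce^{c_0(2X-2\sqrt k)}.\tag{E.8}$$
There are three kinds of such crossings.

- Those inside the tube satisfy the bound by the definition of a rapid crossing.
- Those avoiding the core see an environment with density at most $3$. Prepending a connector bounds their contribution by $Ce^{c_0X}$.
- The others have at least $k^3/2$ legs. By Lemma B.1 they contribute at most $e^{Ck-c_0k^3/2}$.

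The planted slab has density at most $e^{Ckr}$. So by Lemma B.1, with probability $1-o(1)$ the path in (E.7) has at most $Ckr$ legs. There are then at most $r^Ck^{Cr}$ possibilities for the sequence of starting cells of its first crossings of periods.

The gain of this path is at most the sum of the gains of these crossings and of two crossings of partial periods. By Lemma B.1 and a union bound, the last two gain $O(\sigma\log r)$ with probability $1-o(1)$. The periods are independent, so (E.8) shows that (E.7) occurs without a rapid crossing with probability at most
$$o(1)+r^Ck^{Cr}e^{-c_0r\sqrt k/2}.$$
We fix $k$ so large that this is $o(1)$.

*Step 5: conclusion.* With probability at least $1/2$, we have $H''\le H_n$ and some period of the new slab is counted in $\#(\gamma'')$. Use (E.6) and average over $t$. Under $\mathbb Q_{n+r}$, the minimizer then has $\mathbb E\#\ge c_rn$, where $c_r>0$ does not depend on $\lambda$. Jensen's inequality gives
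$$e^{(n+r)\Pi\psi(\lambda)}\ge Z_{n+r}\,e^{\lambda\sigma c_rn/r}.$$
Therefore $\Psi\le\lambda(\Pi v(\lambda)-c_r\sigma/r)$. By Lemma E.1(b), this is at most $-\lambda\sigma c_r/(2r)$ when $\lambda\sigma$ is small. ∎

### E.4. Decay of the oscillation

Fix an observable of range $\rho\le L^{\beta/8}$. Let $C_*$ be a large constant and then $\eta$ a small one, both depending only on $d$.

Call a pair $(\bar\varphi,\omega)$ *valid* at a good scale if there is a variable $Y\ge0$, depending only on the slab $(0,\ell)$ and with $\mathbb Ee^{Y/2}\le C_*$, such that the following holds. Every path in this slab that starts in layer $0$ within $w$ of the origin has $\hat T\ge-\sigma Y$, and every geodesic crossing among these paths satisfies
$$|\Phi(\gamma)-\bar\varphi\ell|\le\omega\ell\big(1+\eta(\hat T(\gamma)/\sigma+Y)\big).\tag{E.9}$$
By Lemma B.1, the pair $(1/2,1/2)$ is valid at the first good scale.

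Suppose $(\bar\varphi,\omega)$ is valid, with $\omega\ge L^{-\beta/20}$. On $G$, consider the value of $\Phi$ on the common crossing in Lemma E.2(2). It is either at most $\bar\varphi\ell$ or at least $\bar\varphi\ell$. One of these two events has probability at least $1/3$ given $E$; call it $G'$. We treat the first case, the second being symmetric.

Let $\gamma$ be a geodesic crossing of $(0,n\ell)$ that starts within $w$ of the origin. Let $\gamma^{(i)}$ be its first crossing of $(i\ell,(i+1)\ell)$. Put
$$\Sigma=n+\hat T(\gamma)_+/\sigma+\Theta.$$

Let $Y_{i,x}$ be the translate of $Y$ to slab $i$ and transversal position $wx$, for $x\in\mathbb Z^{d-1}$. These variables are independent for different $i$. Summing exponential moments over all sequences $(x_i)$ started at $0$ gives
$$\sum_iY_{i,x_i}\le C\Big(n+\sum_i|x_{i+1}-x_i|+\Theta\Big).$$
For positions visited in order by $\gamma$, Lemma B.1 bounds the right side by $C\Sigma$. In particular, the edges of $\gamma$ outside the crossings $\gamma^{(i)}$ have total time at most $C\sigma\Sigma$. This has two consequences.

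First, let $b_i$ be the furthest advance of $\gamma$ beyond layer $i\ell$ before $\gamma^{(i)}$ starts. It is made by a path in slab $i$, disjoint from $\gamma^{(i)}$, whose time is at least $\mu b_i-\sigma Y_{i,x}$ for the appropriate $x$. Thus $\mu\sum b_i\le C\sigma\Sigma$. Moreover,
$$\Big|\Phi(\gamma)-\sum_i\Phi(\gamma^{(i)})\Big|\le\sum_i(b_i+2\rho+1).$$

Second, in all but $C\sigma\Sigma/(\mu\ell)$ of the periods counted by $\#(\gamma)$, the first crossing of the middle belongs to the rapid crossing. This follows from Lemma E.2(3). In those periods its value of $\Phi$ is at most $\bar\varphi\ell$.

Both $\sigma/\ell$ and $\rho/\ell$ are at most $CL^{-\beta/12}$, so these errors are negligible against $\eta\omega$. Summing (E.9) gives
$$-\omega\ell(n+C\eta\Sigma)\le\Phi(\gamma)-\bar\varphi n\ell\le\omega\ell\big(n-\#(\gamma)+C\eta\Sigma\big).\tag{E.10}$$

Now let $j+i$ be a later good index, with $i$ at least a large constant, and denote its parameters by $\ell',w',\sigma'$. Take $n=K^i$. Then $\ell'=n\ell$ is a multiple of $\Pi$, and $w'\le n^Cw$.

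Apply Lemma E.3 in (E.10), and choose $\eta$ small. For some $c_1=c_1(d)>0$, put
$$\bar\varphi'=\bar\varphi-2c_1\omega,\qquad\omega'=(1-c_1)\omega.$$
Then all geodesic crossings of $(0,\ell')$ starting within $w'$ of the origin satisfy
$$|\Phi(\gamma)-\bar\varphi'\ell'|\le\omega'\ell'+C\omega\ell\big(\hat T(\gamma)_+/\sigma+\Theta_{\max}\big),$$
where $\Theta_{\max}$ is a maximum of $n^C$ variables of type $\Theta$.

By Lemma E.1(b), $\sigma'\le c\eta n\sigma$. By Lemma B.1 at the new scale, $\hat T_+/\sigma'\le\hat T/\sigma'+\Theta'+C$. Hence (E.9) holds at the new scale with
$$Y'=\Theta'+C+C\Theta_{\max}/(\eta n).$$
For $n$ large, $\mathbb Ee^{Y'/2}\le C_*$. Replacing $Y'$ by the least variable with the required properties makes it depend only on its slab. So $(\bar\varphi',\omega')$ is valid.

There are $c\log L$ good scales. We iterate until they are exhausted or until $\omega$ is about to fall below $L^{-\beta/20}$. This produces a valid pair with $\omega\le L^{-2\chi}$, for some $\chi=\chi(d)\le\beta/8$.

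At this final scale $\ell$ divides $n_1$, and connectors give $\mathbb E\hat T(\gamma_{n\ell})_+\le Cn\sigma$. Taking expectations in (E.10) yields
$$\big|\mathbb E\Phi(\gamma_{n\ell})/(n\ell)-\bar\varphi\big|\le C\omega\le L^{-\chi}\qquad\text{for every }n.\qquad∎$$
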